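\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{knownthm}{Theorem}
\renewcommand{\theknownthm}{\Alph{knownthm}}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\de}{\partial}
\renewcommand{\Re}{\operatorname{Re}}

\title[The sharp constant in Mori's theorem]
{The sharp constant in Mori's theorem: an evolution family approach}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 30C62; Secondary 30C75, 33E05}
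\keywords{Mori's conjecture; quasiconformal mapping; evolution family; H\"older continuity}

\begin{document}

\begin{abstract}
By a theorem of Mori from 1956, a $K$-quasiconformal automorphism $f$ of the unit disk with $f(0)=0$ is H\"older continuous with exponent $1/K$ and constant $16$. We prove that
$$
|f(z)-f(w)|\le 16^{1-1/K}|z-w|^{1/K},
$$
which settles the problem known as Mori's conjecture. The constant is best possible for every $K\ge1$. The best earlier bound of this form that we know of is $46^{1-1/K}$, due to Qiu. The proof follows the pattern of Loewner theory: we embed $f$ in an evolution family and establish a sharp inequality for the generator at each instant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Mori's theorem}

Let $\D$ be the unit disk in $\C$ and let $K\ge 1$. A sense-preserving homeomorphism $f$ between plane domains is \emph{$K$-quasiconformal} if it belongs to $W^{1,2}_{\rm loc}$ and its Beltrami coefficient $\beta_f:=\de_{\bar z}f/\de_z f$ satisfies $\|\beta_f\|_\infty\le (K-1)/(K+1)$. We write $\Q_K$ for the family of $K$-quasiconformal maps of $\D$ onto itself that fix the origin. Put $z^*:=1/\bar z$. Each $f\in\Q_K$ extends to a $K$-quasiconformal automorphism of $\C$ with $f(z^*)=f(z)^*$, and we identify $f$ with this extension.

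In 1956, Mori \cite{Mori} proved that every $f\in \Q_K$ satisfies
\begin{equation}\label{mori}
|f(z)-f(w)|\le M|z-w|^{1/K}\qquad(z,w\in\overline\D)
\end{equation}
with $M=16$, and that no smaller number works for all $K$ at once. Let $M(K)$ denote the least constant in \eqref{mori} for a given $K$. Lehto and Virtanen \cite[p.~68]{LV} showed that $M(K)\ge 16^{1-1/K}$. The assertion
$$
M(K)=16^{1-1/K}
$$
is known as \emph{Mori's conjecture}; see \cite{AVV} and \cite{BV}.

For $w=0$ the sharp constant is $4^{1-1/K}$, by a result of Wang \cite{Wang}. For arbitrary pairs, bounds that tend to $1$ as $K\to1$ were found in the 1980s. Fehlmann and Vuorinen \cite{FV} obtained one in every dimension and surveyed the earlier estimates. In the plane, Anderson, Vamanamurthy and Vuorinen proved $M(K)\le 64^{1-1/K}$ (see \cite{AVV}), and in 1997 Qiu \cite{Qiu} lowered this to $46^{1-1/K}$. We know of no later reduction of the base $46$.

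\subsection{Loewner's method and quasiconformality}

In Loewner theory one studies a map by embedding it in an evolution family. Becker \cite{Becker} discovered that quasiconformal extendibility then follows from a condition on the generator, checked one instant at a time. Variants are due to Betker \cite{Betker} and to Gumenyuk and Hotta \cite{GH}. Hotta \cite{Hotta} proved the criterion for generators whose distinguished point moves arbitrarily in $\overline\D$; see \cite{GP} for another proof. His argument freezes this point, treats interior and boundary positions separately, concatenates the frozen pieces, and passes to the limit of small time steps.

Our approach to Mori's problem also checks a generator one instant at a time. It applies because the conjectured inequality survives concatenation. Indeed, it can be written as
\begin{equation}\label{logform}
\log\frac{16}{|z-w|}\le K\log\frac{16}{|f(z)-f(w)|},
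\end{equation}
and if this holds for two maps with the factors $K_1$ and $K_2$, then it holds for their composition with the factor $K_1K_2$. We therefore embed $f$ in an evolution family, which now consists of quasiconformal maps. The moving points are the images of $z$ and $w$. At each instant we freeze them, and use one estimate if they are near the centre and another if they are not. The pair may pass between the two regimes any number of times. Since our family is differentiable in time, these estimates take the form of a differential inequality.

The parametric representation of quasiconformal maps goes back to Shah \cite{Shah}. The reduction of a distortion estimate to its infinitesimal form is also classical; Gehring and Reich \cite{GR} used it for the distortion of area. What is new here is the sharp infinitesimal inequality, Theorem \ref{infinitesimal}.

\subsection{Main results}

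Our main theorem confirms Mori's conjecture.

\begin{thm}\label{main}
Let $K\ge1$ and $f\in\Q_K$. Then
\begin{equation}\label{mainineq}
16^{1-K}|z-w|^{K}\le|f(z)-f(w)|\le 16^{1-1/K}|z-w|^{1/K}
\end{equation}
for all $z,w\in\overline\D$. Both constants are best possible for each $K$. In particular, $M(K)=16^{1-1/K}$.
\end{thm}

It is obtained by integrating the following estimate. An \emph{admissible vector field} is the initial velocity of a deformation of the identity through maps $\phi_h\in\Q_{e^h}$; the precise meaning is given in Definition \ref{admissible}.

\begin{thm}\label{infinitesimal}
Let $V$ be an admissible vector field. Then, for all distinct $z,w\in\D\setminus\{0\}$,
\begin{equation}\label{infineq}
\Re\frac{V(z)-V(w)}{z-w}<\log\frac{16}{|z-w|}.
\end{equation}
\end{thm}

The delicate configurations in \eqref{infineq} are those close to the unit circle. There the separation of $z$ and $w$ has an angular and a radial part, and estimating the two independently loses the constant $16$. We couple them through the triple $z,w,z^*$: if $z$ and $w$ separate fast, then $z$ cannot approach its mirror image fast.

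The remaining sections are arranged as follows. Section \ref{S2} introduces the evolution families and recalls the classical results we need. Section \ref{S3} contains the proof of Theorem \ref{infinitesimal}, in two cases according to the size of $|z|+|w|$. In Section \ref{S4} we deduce Theorem \ref{main}, apply it to Loewner chains, and comment on the exact modulus of continuity.

\section{Preliminaries}\label{S2}

\subsection{Evolution families and admissible vector fields}

For $\beta\in L^\infty(\C)$ with $\|\beta\|_\infty<1$, let $f^\beta$ be the unique quasiconformal automorphism of $\C$ that has Beltrami coefficient $\beta$ and fixes $0$ and $1$. Area measure is denoted by $dA$.

\begin{knownthm}[{\cite{AB}, \cite[Chapter V]{Ahlfors}}]\label{ABthm}
Suppose that $\beta_h=h\nu+o(h)$ in $L^\infty(\C)$ as the real parameter $h$ tends to $0$. Then $f^{\beta_h}(z)=z+hV(z)+o(h)$ for each $z\in\C$, where
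\begin{equation}\label{variation}
V(z)=-\frac1\pi\iint_\C\nu(\zeta)\left(\frac1{\zeta-z}-\frac z{\zeta-1}+\frac{z-1}{\zeta}\right)dA(\zeta).
\end{equation}
\end{knownthm}

\begin{definition}\label{admissible}
A function $V:\C\to\C$ is an \emph{admissible vector field} if there are maps $\phi_h$, $h\ge0$, such that
\begin{enumerate}
\item[AV1.] $\phi_h\in\Q_{e^h}$ and $\phi_h(1)=1$;
\item[AV2.] $\beta_{\phi_h}=h\nu+o(h)$ in $L^\infty(\C)$ as $h\downarrow0$, for some $\nu$;
\item[AV3.] $V(z)=\lim_{h\downarrow0}(\phi_h(z)-z)/h$ for all $z\in\C$.
\end{enumerate}
\end{definition}

Such a field is given by \eqref{variation}. Moreover $\|\nu\|_\infty\le1/2$, because $\|\beta_{\phi_h}\|_\infty\le\tanh(h/2)$. For distinct $a,b\in\C$ we put
\begin{equation}\label{defD}
D(a,b):=\Re\frac{V(a)-V(b)}{a-b}=\frac{d}{dh}\Big|_{h=0^+}\log|\phi_h(a)-\phi_h(b)|.
\end{equation}

The next lemma is the standard parametric representation. We include the proof to fix the normalization of time.

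\begin{lem}\label{embedding}
Let $K>1$ and let $f\in\Q_K$ satisfy $f(1)=1$. There are maps $f_t\in\Q_{e^{|t|}}$, $t\in\R$, with $f_0=\mathrm{id}$ and $f_{\log K}=f$, and admissible vector fields $V_t$, such that
$$
\frac{d}{dt}f_t(z)=V_t(f_t(z))\qquad(z\in\C,\ t\in\R).
$$
\end{lem}

\begin{proof}
Put $k_t:=\tanh(t/2)$ and $\nu_0:=\beta_f/k_{\log K}$, so that $\|\nu_0\|_\infty\le1$. Let $f_t:=f^{k_t\nu_0}$. Symmetry in the unit circle is a real-linear condition on a Beltrami coefficient. Hence, by uniqueness, $f_t$ commutes with $z\mapsto z^*$, and so $f_t\in\Q_{e^{|t|}}$.

Consider the evolution family $\varphi_{s,t}:=f_t\circ f_s^{-1}$. By the chain rule,
$$
\beta_{\varphi_{s,t}}\circ f_s=\frac{(k_t-k_s)\nu_0}{1-k_sk_t|\nu_0|^2}\cdot\frac{\de_zf_s}{\overline{\de_zf_s}}.
$$
The modulus of the right-hand side is at most $|k_t-k_s|/(1-k_sk_t)=k_{|t-s|}$, so $\varphi_{s,t}\in\Q_{e^{|t-s|}}$. The same formula shows that $t\mapsto\beta_{\varphi_{s,t}}$ is differentiable in $L^\infty(\C)$. By Theorem \ref{ABthm} the derivative $V_s:=\de_t\varphi_{s,t}|_{t=s}$ exists, and it is admissible with $\phi_h=\varphi_{s,s+h}$. It remains to differentiate $f_t=\varphi_{s,t}\circ f_s$ at $t=s$.
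\end{proof}

\subsection{Elliptic integrals}

For $0<r<1$ write $r':=\sqrt{1-r^2}$. Let $\KK(r)$ and $\EE(r)$ be the complete elliptic integrals of the first and second kind with modulus $r$. Set
$$
\mu(r):=\frac\pi2\,\frac{\KK(r')}{\KK(r)},\qquad N(r):=\frac2\pi\,\KK(r)\KK(r').
$$
Thus $\mu(r)$ is the modulus of the Gr\"otzsch ring $\D\setminus[0,r]$. It decreases from $\infty$ to $0$, and $\mu(r)-\log(4/r)\to0$ as $r\to0$. We use the following standard facts \cite{AVV,LV}:
\begin{equation}\label{mufacts}
\frac{d}{dr}\log\mu(r)=-\frac1{rr'^2N(r)},\qquad \mu(r)<\log\frac4r,\qquad \Big(\frac2\pi\KK(r)\Big)^2\le\frac1{r'}.
\end{equation}
The last one holds because $\pi/(2\KK(r))$ is the arithmetic-geometric mean of $1$ and $r'$. In terms of
$$
\BB(r):=\frac{\EE(r)-r'^2\KK(r)}{r^2}=\int_0^{\pi/2}\frac{\cos^2\theta\,d\theta}{\sqrt{1-r^2\sin^2\theta}},
$$
the formula for the derivative of $\KK$ and Legendre's relation read
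\begin{equation}\label{legendre}
\frac{d\KK(r)}{dr}=\frac{r\BB(r)}{r'^2},\qquad r^2\BB(r)\KK(r')+r'^2\BB(r')\KK(r)=\frac\pi2.
\end{equation}

\subsection{Distortion of triples}

In the next two theorems, $F$ is a $K$-quasiconformal automorphism of $\C$ and $a,b,c\in\C$ are distinct. A tilde indicates that a quantity is computed from $F(a),F(b),F(c)$ instead of $a,b,c$.

\begin{knownthm}[{Agard \cite{Agard}; see also \cite{Martin}}]\label{agard}
Let $x:=|a-b|/|a-c|$ and $r:=(1+x)^{-1/2}$. Then $\mu(\tilde r)\le K\mu(r)$.
\end{knownthm}

\begin{knownthm}[{Agard and Gehring \cite{AG}}]\label{agardgehring}
Let $\sigma:=|b-c|/(|a-b|+|a-c|)$, and define $r\in(0,1/\sqrt2\,]$ by $2rr'=\sigma$. Then $\mu(r)\le K\mu(\tilde r)$.
\end{knownthm}

\begin{rem}
Theorem \ref{agardgehring} is usually stated with $r=\sin(\frac12\arcsin\sigma)$. It also follows from Theorem \ref{agard}. Normalize $b=F(b)=1$ and $c=F(c)=-1$, and lift $F$ through $J(\zeta)=(\zeta+1/\zeta)/2$ to a $K$-quasiconformal map $\hat F$ that fixes $0$ and $\infty$. If $a=J(\zeta)$ with $|\zeta|\ge1$, then $r=(1+|\zeta|^2)^{-1/2}$ and $\tilde r\le(1+|\hat F(\zeta)|^2)^{-1/2}$. Now apply Theorem \ref{agard} to $\hat F^{-1}$ and the triple $0,\hat F(\zeta),1/\hat F(\zeta)$.
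\end{rem}

\section{The infinitesimal inequality}\label{S3}

This section is devoted to Theorem \ref{infinitesimal}. Throughout, $V$ is admissible, $\phi_h$ and $\nu$ are as in Definition \ref{admissible}, and $D$ is defined by \eqref{defD}.

\subsection{Lemmas on triples}

We first bound the function $N$.

\begin{lem}\label{Nbounds}
The following inequalities hold:
\begin{enumerate}
\item[(i)] $2N(r)<\log\dfrac{20}{(rr')^2}$ for $0<r<1$;
\item[(ii)] $(1-2r^2)N(r)\le\log\dfrac8\sigma-\sigma^2$ for $0<r\le1/\sqrt2$, where $\sigma=2rr'$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $X:=\BB(r)\KK(r')$ and $Y:=\BB(r')\KK(r)$. By \eqref{legendre},
\begin{align*}
\frac\pi2\,rr'^2\frac{d}{dr}\big(N(r)+\log (rr')\big)
&=r^2X-r'^2Y+(r'^2-r^2)(r^2X+r'^2Y)\\
&=2r^2r'^2(X-Y).
\end{align*}
The quotient $\BB(r)/\KK(r)$ is the mean of $\cos^2\theta$ on $[0,\pi/2]$ with respect to the weight $(1-r^2\sin^2\theta)^{-1/2}$. Increasing $r$ multiplies this weight by an increasing function of $\theta$, while $\cos^2\theta$ decreases. By Chebyshev's integral inequality, $\BB/\KK$ is therefore decreasing. Hence $X\ge Y$ for $r\le r'$ and $X\le Y$ for $r\ge r'$, so $N(r)+\log(rr')$ is largest at $r=1/\sqrt2$. There $(rr')^2=1/4$ and $\KK(r)=1.85407\ldots$, which gives
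$$
2N(1/\sqrt2)=4.3768\ldots<4.38<\log80.
$$

(ii) Write $u:=r^2$. We have $N(r)=(2\KK(r)/\pi)^2\mu(r)$ and
$$
0\le\frac{1-2u}{r'}=r'-\frac u{r'}\le1-\frac32u.
$$
Thus \eqref{mufacts} yields
$$
(1-2u)N(r)\le\Big(1-\frac32u\Big)\log\frac4r=\log\frac4r-\frac34u\log\frac{16}u.
$$
Since $4/r\le8/\sigma$ and $\sigma^2=4u(1-u)$, it suffices to check that $\frac34\log(16/u)+4u\ge4$. The left-hand side is smallest at $u=3/16$, where it equals $\frac34(1+\log(256/3))=4.08\ldots$.
\end{proof}

These bounds give elementary infinitesimal forms of Theorems \ref{agard} and \ref{agardgehring}.

\begin{lem}\label{triples}
Let $a,b,c\in\C$ be distinct, and let $x$ and $\sigma$ be as in Theorems \ref{agard} and \ref{agardgehring}. Then
\begin{gather}
D(a,b)-D(a,c)\le\log\frac{20(1+x)^2}{x},\label{triple1}\\
D(b,c)-\frac{|a-b|\,D(a,b)+|a-c|\,D(a,c)}{|a-b|+|a-c|}\le\log\frac8\sigma-\sigma^2.\label{triple2}
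\end{gather}
\end{lem}

\begin{proof}
We evaluate each quantity on the triple $\phi_h(a),\phi_h(b),\phi_h(c)$, and use a dot for the derivative at $h=0^+$. The left-hand sides of \eqref{triple1} and \eqref{triple2} are then $\dot x/x$ and $\dot\sigma/\sigma$.

Let $r=(1+x)^{-1/2}$. Theorem \ref{agard} with $K=e^h$, together with \eqref{mufacts}, gives $-\dot r\le rr'^2N(r)$. As $x=r'^2/r^2$, we obtain
$$
\frac{\dot x}x=-\frac{2\dot r}{rr'^2}\le2N(r).
$$
Since $(rr')^{-2}=(1+x)^2/x$, Lemma \ref{Nbounds}(i) proves \eqref{triple1}.

Next let $r\le1/\sqrt2$ be defined by $2rr'=\sigma$. If $\sigma<1$, then $r$ is a smooth function of $\sigma$, and Theorem \ref{agardgehring} gives $\dot r\le rr'^2N(r)$. Hence
$$
\frac{\dot\sigma}\sigma=\frac{(1-2r^2)\dot r}{rr'^2}\le(1-2r^2)N(r).
$$
If $\sigma=1$, then $\dot\sigma\le0$ by the triangle inequality, so the same bound for $\dot\sigma/\sigma$ holds. Lemma \ref{Nbounds}(ii) now proves \eqref{triple2}.
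\end{proof}

The last lemma will control the right-hand side of \eqref{triple1} when $c=a^*$.

\begin{lem}\label{elementary}
For $0<\rho<1$ put
$$
\delta:=\frac{1-\rho^2}{\rho},\qquad \omega(\rho):=\frac{\rho(1-\rho^2)}{1+\rho^2}.
$$
Then, for every $d>0$,
\begin{equation}\label{elem}
\omega(\rho)\log\frac{5(d+\delta)^2}{4\delta}\le 0.68\,(1-\rho)+\frac{d^2}4.
\end{equation}
\end{lem}

\begin{proof}
Write $\omega=\omega(\rho)$, $v:=\sqrt{2(1-\rho^2)}$ and $W:=\rho d/v+v/2$. Then $(d+\delta)^2/\delta=2W^2/\rho$. Since $\log W\le W-1$, the left-hand side of \eqref{elem} is at most
$$
\omega\Big(\log\frac5{2\rho}-2+v\Big)+\frac{2\omega\rho d}v.
$$
The inequality between the arithmetic and geometric means gives $v\le(1+v^2)/2=3/2-\rho^2$ and
$$
\frac{2\omega\rho d}{v}\le\frac{d^2}4+\frac{4\omega^2\rho^2}{v^2}
=\frac{d^2}4+\omega\,\frac{2\rho^3}{1+\rho^2}\le\frac{d^2}4+\omega\rho^2.
$$
With $C:=\frac52e^{-1/2}>1$, the left-hand side of \eqref{elem} is therefore at most
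$$
\frac{d^2}4+\omega\log\frac C\rho=\frac{d^2}4+(1-\rho)\cdot\frac{1+\rho}{1+\rho^2}\cdot\rho\log\frac C\rho.
$$
Here $(1+\rho)/(1+\rho^2)\le(1+\sqrt2)/2$ and $0<\rho\log(C/\rho)\le C/e$. The product of these two upper bounds is $\frac54(1+\sqrt2)e^{-3/2}=0.6733\ldots<0.68$.
\end{proof}

For the rest of the section, $z$ and $w$ are distinct points of $\D\setminus\{0\}$, and
$$
d:=|z-w|,\qquad S:=|z|+|w|<2.
$$

\subsection{The case when $|z|+|w|$ is small}

Near the centre we estimate the integral in \eqref{variation} directly.

\begin{thm}\label{inner}
If $S\le1$, then $D(z,w)\le\log(4/d)+\arcsin S$.
\end{thm}

\begin{proof}
By \eqref{variation}, for distinct $a,b\in\C$,
$$
D(a,b)=-\frac1\pi\Re\iint_\C\nu(\zeta)\left(\frac1{(\zeta-a)(\zeta-b)}-\frac1{\zeta(\zeta-1)}\right)dA(\zeta).
$$
We have $|z-w|=|z^*-w^*|/(|z^*||w^*|)$. Since $\phi_h$ fixes $0$ and commutes with the reflection, it follows that
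$$
2D(z,w)=D(z,w)+D(z^*,w^*)-D(0,z^*)-D(0,w^*)=-\frac1\pi\Re\iint_\C\nu\,P\,dA,
$$
where
\begin{align*}
P(\zeta)&:=\frac1{(\zeta-z)(\zeta-w)}+\frac1{(\zeta-z^*)(\zeta-w^*)}-\frac1{\zeta(\zeta-z^*)}-\frac1{\zeta(\zeta-w^*)}\\
&\phantom{:}=\frac1{(\zeta-z)(\zeta-w)}+\frac{G(\zeta)-1}{\zeta^2},
\qquad G(\zeta):=\frac1{(1-\bar z\zeta)(1-\bar w\zeta)}.
\end{align*}
Note that $\zeta^2P(\zeta)=\overline{G(\zeta^*)}+G(\zeta)-1$. Thus $|\zeta^2P(\zeta)|$ is invariant under $\zeta\mapsto\zeta^*$, and so is the measure $|\zeta|^{-2}dA$. Using $\|\nu\|_\infty\le1/2$, we obtain
\begin{equation}\label{I12}
D(z,w)\le\frac1{4\pi}\iint_\C|P|\,dA=\frac1{2\pi}\iint_\D|P|\,dA\le I_1+I_2,
\end{equation}
where
$$
I_1:=\frac1{2\pi}\iint_\D\frac{dA(\zeta)}{|\zeta-z||\zeta-w|},\qquad
I_2:=\frac1{2\pi}\iint_\D\frac{|G(\zeta)-1|}{|\zeta|^2}\,dA(\zeta).
$$

To estimate $I_1$, introduce the elliptic coordinates
$$
\zeta=\frac{z+w}2+\frac{z-w}2\cosh(\eta+i\theta)\qquad(\eta>0,\ 0\le\theta<2\pi).
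$$
Then $dA=|\zeta-z||\zeta-w|\,d\eta\,d\theta$, and $|\zeta|\sim (d/4)e^\eta$ uniformly in $\theta$ as $\eta\to\infty$. Hence
$$
\frac1{2\pi}\iint_{|\zeta|<R}\frac{dA(\zeta)}{|\zeta-z||\zeta-w|}=\log\frac{4R}d+o(1)\qquad(R\to\infty).
$$
The integrand equals $|G(\zeta^*)|/|\zeta|^2$, and the mean of $|G|$ over a circle about $0$ in $\D$ is at least $|G(0)|=1$. So the annulus $1<|\zeta|<R$ contributes at least $\log R$. Therefore $I_1\le\log(4/d)$.

To estimate $I_2$, write $G(\zeta)=1+\sum_{n\ge1}c_n\zeta^n$. Then $|c_n|\le\sum_{j=0}^n|z|^j|w|^{n-j}\le S^n$. By the Cauchy--Schwarz inequality on each circle and Parseval's formula,
$$
I_2\le\int_0^1\Big(\sum_{n\ge1}S^{2n}\rho^{2n-2}\Big)^{1/2}d\rho=\int_0^1\frac{S\,d\rho}{\sqrt{1-S^2\rho^2}}=\arcsin S.
$$
Inserting both bounds in \eqref{I12} completes the proof.
\end{proof}

\subsection{The case when $|z|+|w|$ is large}

Away from the centre we combine three triples. Their error terms of order $d^2$ have opposite signs.

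\begin{thm}\label{outer}
If $S\ge0.98$, then $D(z,w)<\log(16/d)$.
\end{thm}

\begin{proof}
Put $\Delta:=D(z,w)-\log(16/d)$. First apply \eqref{triple2} to $(a,b,c)=(0,z,w)$, for which $\sigma=d/S$. After multiplication by $S$ this gives
\begin{equation}\label{angular}
S\Delta\le S\log\frac S2-\frac{d^2}S+|z|\,D(0,z)+|w|\,D(0,w).
\end{equation}

Next apply \eqref{triple1} to $(a,b,c)=(z,w,z^*)$. Let $\rho:=|z|$, so that $|z-z^*|=1/\rho-\rho=\delta$ in the notation of Lemma \ref{elementary}, and $x=d/\delta$. Differentiating the identity
$$
|\phi_h(z)-\phi_h(z^*)|=\frac1{|\phi_h(z)|}-|\phi_h(z)|
$$
shows that $D(z,z^*)=-\frac{1+\rho^2}{1-\rho^2}D(0,z)$. Hence \eqref{triple1} becomes
$$
\frac{1+\rho^2}{1-\rho^2}\,D(0,z)\le\log\frac{20(d+\delta)^2}{d\delta}-D(z,w)=\log\frac{5(d+\delta)^2}{4\delta}-\Delta.
$$
We multiply by $\omega(\rho)$ and use Lemma \ref{elementary} to get
\begin{equation}\label{radial}
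|z|\,D(0,z)\le0.68\,(1-|z|)+\frac{d^2}4-\omega(|z|)\Delta.
\end{equation}
The triple $(w,z,w^*)$ gives the same inequality with $w$ in place of $z$.

Substituting \eqref{radial} and its counterpart for $w$ in \eqref{angular}, we arrive at
\begin{equation}\label{combined}
\big(S+\omega(|z|)+\omega(|w|)\big)\Delta\le\psi(S)+d^2\Big(\frac12-\frac1S\Big),
\end{equation}
where $\psi(S):=S\log(S/2)+0.68\,(2-S)$. The function $\psi$ is convex and $\psi(2)=0$. Since $\log0.49<-0.713$, we also have
$$
\psi(0.98)<-0.98\cdot0.713+0.68\cdot1.02=-0.00514.
$$
Thus $\psi\le0$ on $[0.98,2]$. The last term in \eqref{combined} is negative because $S<2$. Consequently $\Delta<0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{infinitesimal}}]
For $S\ge0.98$ the assertion is Theorem \ref{outer}. Suppose that $S<0.98$. Since $0<\pi/2-\log4<0.2$, we have
$$
\sin(\log4)>\cos0.2>1-\tfrac12(0.2)^2=0.98.
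$$
Hence $\arcsin S<\log4$, and Theorem \ref{inner} gives $D(z,w)<\log(16/d)$.
\end{proof}

\section{Proof of Theorem \ref{main} and further results}\label{S4}

\subsection{Proof of Theorem \ref{main}}

We begin with the known lower bound for $M(K)$, and recall its proof for completeness.

\begin{lem}[{\cite[p.~68]{LV}}]\label{sharp}
$M(K)\ge16^{1-1/K}$ for every $K\ge1$.
\end{lem}

\begin{proof}
For $0<\alpha<\pi$, let $H_\alpha$ be the upper half of $\D$, regarded as a quadrilateral with vertices $-1,0,1,e^{i\alpha}$. The map $(\zeta+1/\zeta)/2$ takes it onto a half-plane, and takes a pair of opposite sides onto $(-\infty,-1]$ and $[\cos\alpha,1]$. These intervals bound a Teichm\"uller ring of modulus $2\mu(\sin(\alpha/2))$. So the extremal distance between the two sides in $H_\alpha$ is $(2/\pi)\mu(\sin(\alpha/2))$.

Define $\gamma\in(0,\pi)$ by
\begin{equation}\label{gamma}
K\mu\Big(\sin\frac\gamma2\Big)=\mu\Big(\sin\frac\alpha2\Big).
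$$
The affine stretch between the corresponding rectangles induces a $K$-quasiconformal map of $H_\alpha$ onto $H_\gamma$ that respects the vertices. Reflection in the real axis extends it to some $f\in\Q_K$ with $f(e^{\pm i\alpha})=e^{\pm i\gamma}$. As $\alpha\to0$, relation \eqref{gamma} gives
$$
K\log\frac{16}{2\sin\gamma}=\log\frac{16}{2\sin\alpha}+o(1).
$$
Hence $|f(e^{i\alpha})-f(e^{-i\alpha})|/|e^{i\alpha}-e^{-i\alpha}|^{1/K}\to16^{1-1/K}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
If $K=1$, then $f$ is a rotation and there is nothing to prove. Let $K>1$. After a rotation we may assume that $f(1)=1$. Take $f_t$ and $V_t$ from Lemma \ref{embedding}, and fix distinct $z,w\in\D\setminus\{0\}$. The points $z_t:=f_t(z)$ and $w_t:=f_t(w)$ remain distinct and stay in $\D\setminus\{0\}$. The function
$$
L(t):=\log\frac{16}{|z_t-w_t|}
$$
is differentiable everywhere, and by Theorem \ref{infinitesimal}
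$$
\frac{dL}{dt}(t)=-\Re\frac{V_t(z_t)-V_t(w_t)}{z_t-w_t}>-L(t).
$$
Thus $e^tL(t)$ is increasing, and $L(0)<KL(\log K)$. This proves \eqref{logform}, which is the upper bound in \eqref{mainineq}. By continuity that bound holds for all $z,w\in\overline\D$. It is sharp by Lemma \ref{sharp}.

The lower bound in \eqref{mainineq} is the upper bound for $f^{-1}$. Since $\Q_K$ is closed under taking inverses, it is valid and sharp as well.
\end{proof}

\begin{rem}
The number $16$ is also sharp in Theorem \ref{infinitesimal}. If it could be replaced by some $c\in(2,16)$, the same integration would give $M(K)\le c^{1-1/K}$, contrary to Lemma \ref{sharp}.
\end{rem}

Returning to Loewner chains, we obtain a modulus of continuity jointly in time and space.

\begin{cor}
Let $(g_t)_{t\ge0}$ be a decreasing Loewner chain in $\D$ with $g_0=\mathrm{id}$ and $\de_tg_t(z)=-z\,\de_zg_t(z)\,q(z,t)$. Suppose that $|q-1|\le k|q+1|$ for some $k\in[0,1)$, and put $K:=(1+k)/(1-k)$. Then
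$$
|g_s(\zeta)-g_t(\xi)|\le16^{1-1/K}|e^{-s}\zeta-e^{-t}\xi|^{1/K}\qquad(s,t\ge0,\ \zeta,\xi\in\de\D).
$$
\end{cor}

\begin{proof}
Apply Betker's theorem (\cite{Betker}, or \cite[Theorem 1.1]{Hotta} with $p\equiv1$ and $\tau\equiv0$) to $(g_t)$ and the chain $e^tz$. It shows that each $g_t$ extends continuously to $\overline\D$, and that $g_t(\zeta)^*\mapsto e^t\zeta$ extends the identity of $\D$ to a $K$-quasiconformal automorphism of $\C$. By inverting and reflecting, we see that $e^{-t}\zeta\mapsto g_t(\zeta)$ defines an element of $\Q_K$. Theorem \ref{main} applies to this map.
\end{proof}

\subsection{The exact modulus of continuity}

Let $\Omega_K(d)$ be the supremum of $|f(z)-f(w)|$ over all $f\in\Q_K$ and all $z,w\in\overline\D$ with $|z-w|=d$. Theorem \ref{main} and the proof of Lemma \ref{sharp} show that
$$
\sup_{0<d\le2}\frac{\Omega_K(d)}{d^{1/K}}=\lim_{d\to0}\frac{\Omega_K(d)}{d^{1/K}}=16^{1-1/K}.
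$$
One may ask further whether the maps in Lemma \ref{sharp} are extremal for a fixed $d$, that is, whether $\Omega_K(2\sin\alpha)=2\sin\gamma$ whenever \eqref{gamma} holds with $\gamma\le\pi/2$. Our argument does not decide this, because the term $-d^2/S$ in \eqref{angular} is spent on absorbing the errors in \eqref{radial}.

\end{document}
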